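# Sharp estimates for Heckman–Opdam and Dunkl kernels, and positive harmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every root system and all positive multiplicities, we prove sharp two-sided estimates for the radial Heckman–Opdam heat kernel, at all times and all pairs of points. The same estimates hold for the full heat kernel when both points lie in one closed chamber. We also prove the uniform estimates for hypergeometric and Bessel functions conjectured by Graczyk and Sawyer, and we estimate the Dunkl kernel of every finite reflection group at all real arguments. As an application, we determine all positive harmonic functions of the Heckman–Opdam Laplacian.

## 1. Results

Let $R$ be a crystallographic root system, possibly non-reduced, spanning a Euclidean space $\mathfrak a$ of dimension $n$. Let $W$ be its Weyl group, $R^+$ a positive system, $\Sigma\subset R^+$ the set of indivisible positive roots, and $\mathfrak a_+$ the open chamber. Fix a $W$-invariant function $k:R\to(0,\infty)$, and let $k=0$ off $R$. Put
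$$x_\alpha=\langle\alpha,x\rangle,\quad \kappa_\alpha=k_\alpha+k_{2\alpha},\quad \rho=\tfrac12\sum_{R^+}k_\alpha\alpha,$$
$$\delta(x)=\prod_{R^+}\big|2\sinh\tfrac{x_\alpha}2\big|^{2k_\alpha},\qquad j_\alpha(x)=\frac{k_\alpha|\alpha|^2}{4\sinh^2(x_\alpha/2)}.$$
The radial and full Heckman–Opdam Laplacians are
$$L=\Delta+\nabla\log\delta\cdot\nabla,\qquad \mathcal Lf=Lf-\sum_{R^+}j_\alpha\,(f-f\circ r_\alpha).$$
Let $p_t(x,y)$ be the kernel of $P_t=e^{t\mathcal L}$ with respect to $\delta(y)dy$. The radial heat kernel is $p_t^W(x,y)=\sum_wp_t(x,wy)$.

The symbols $\lesssim$ and $\asymp$ denote bounds with constants depending only on $R$ and $k$, unless stated otherwise.

**Theorem 1.** For all $t>0$ and $x,y\in\overline{\mathfrak a_+}$,
$$p_t(x,y)\asymp p^W_t(x,y)\asymp t^{-\frac n2}e^{-|\rho|^2t-\langle\rho,x+y\rangle-\frac{|x-y|^2}{4t}}\prod_{\alpha\in\Sigma}\frac{(1+x_\alpha)(1+y_\alpha)\,[t+(1+x_\alpha)(1+y_\alpha)]^{\kappa_\alpha-1}}{(t+x_\alpha y_\alpha)^{\kappa_\alpha}}.$$

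Let $G_\lambda$ and $F_\lambda$ be the non-symmetric and symmetric hypergeometric functions (see §2). For special $k$, the $F_\lambda$ are the spherical functions of the symmetric spaces of noncompact type.

**Theorem 2.** For all $\lambda,x\in\overline{\mathfrak a_+}$,
$$G_\lambda(x)\asymp F_\lambda(x)\asymp e^{\langle\lambda-\rho,x\rangle}\prod_{\alpha\in\Sigma}\frac{1+x_\alpha}{1+\lambda_\alpha x_\alpha}\Big(\frac{1+x_\alpha}{1+x_\alpha+\lambda_\alpha x_\alpha}\Big)^{\kappa_\alpha-1}.$$

**Theorem 3.** Let $W$ be any finite real reflection group, with positive roots $\Sigma$ and multiplicity $\kappa>0$. Its Dunkl kernel $E$ satisfies, for all $x,y\in\overline{\mathfrak a_+}$ and $w\in W$,
$$E(x,wy)\asymp\frac{e^{\langle x,y\rangle}\,\Lambda_w(x,y)}{\prod_{\alpha\in\Sigma}(1+x_\alpha y_\alpha)^{\kappa_\alpha}},\qquad \Lambda_w(x,y)=\max\prod_{j=0}^l\frac1{1+\langle x,y-w_jy\rangle}.$$
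The maximum is over all chains $e=w_0,\dots,w_l=w$ in which each $w_jw_{j-1}^{-1}$ is a reflection.

Since $\Lambda_w\le\Lambda_e=1$, this also estimates the Bessel function $|W|^{-1}\sum_wE(x,wy)$. By (F5) below, it estimates the Dunkl heat kernel everywhere.

For $r\ge0$, let $\mathcal H_r$ be the cone of measurable $h:\mathfrak a\to[0,\infty)$ with $P_th=e^{(r^2-|\rho|^2)t}h$ for all $t>0$. The case $r=|\rho|$ is that of harmonic functions. Let $\mathbb S_r=\{\lambda\in\overline{\mathfrak a_+}:|\lambda|=r\}$.

**Theorem 4.** The formula
$$h(x)=\sum_{w\in W}\int_{\mathbb S_r}G_\lambda(w^{-1}x)\,d\nu_w(\lambda)$$
is a bijection from families $(\nu_w)$ of finite positive measures onto $\mathcal H_r$. Thus the minimal functions are parametrized by $W\times\mathbb S_r$. For every $k>0$, the $|W|$ functions $G_\rho(w^{-1}\cdot)$ form a basis of the bounded harmonic functions.

### Previous results

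*Heat kernel.* The case $y=0$ of Theorem 1 is due to Anker–Ji [AJ] and Anker–Ostellari [AO] for symmetric spaces, and to Schapira [S1] for all $k$. Graczyk and Sawyer [GS4] posed the two-point radial problem and studied $A_1$. Plewa [P] corrected their result and settled rank one. McSwiggen and Sahi [MS] describe sharp heat kernel estimates as a long-standing open problem.

*Hypergeometric functions.* Estimates with constants depending on $\lambda$ are in [S1, NPP]. Graczyk and Sawyer [GS2] conjectured the uniform estimate of $F_\lambda$, and proved it in type $A$ and in rank one.

*Dunkl kernel.* Beyond products of rank-one systems, sharp estimates were known for $A_2$ [GS3] and for dihedral groups [AT]. The Bessel estimate was conjectured in general and proved in type $A$ in [GS1]. For general groups, Langen [La] proved the upper bound for $E(x,y)$ at a fixed regular $y$. Dziubański and Hejna [DH] obtained heat kernel bounds involving chains of reflections, with different Gaussian constants above and below.

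*Harmonic functions.* Schapira [S2] determined the bounded ones for $k\ge1/2$. Theorem 4 is the analogue of the Furstenberg–Karpelevich theorem for symmetric spaces (see [GJT]).

One case is left open here. For $x,y$ in different chambers, we give only the upper bound $p_t\le p_t^W$ for the Heckman–Opdam kernel.

### Method

We prove Theorem 3 first, using a regularity property of certain subgraphs of the Bruhat graph. It gives the heat kernel for bounded times and, with an antisymmetrization argument, Theorem 2. For large times we compare $p_t^W(x,y)$ with $e^{-|x|^2/4t}F_{y/2t}(x)$.

The use of first-order systems along rays follows [RdJ, S1]. The use of a parabolic maximum principle follows [AO, S1, P]. The short-time comparison with the Dunkl heat kernel appears in rank one in [P].

## 2. Preliminaries

### Quoted facts

For (F1)–(F3) see [HS, O, S1, NPP]. For (F4) see [S1, §5]. For the rational statements see [R].

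**(F1)** $G_\lambda$ is the analytic solution of $T_\xi G_\lambda=\langle\lambda,\xi\rangle G_\lambda$, $G_\lambda(0)=1$, where
$$T_\xi f=\partial_\xi f+\sum_{R^+}\frac{k_\alpha\xi_\alpha}{1-e^{-x_\alpha}}(f-f\circ r_\alpha)-\langle\rho,\xi\rangle f.$$
It is entire in $\lambda$, positive for real $\lambda$, and satisfies $|G_\lambda|\le G_{\operatorname{Re}\lambda}$. It and its gradient grow at most exponentially, locally uniformly in $\lambda$. We have $\mathcal LG_\lambda=(\langle\lambda,\lambda\rangle-|\rho|^2)G_\lambda$. The function $F_\lambda=|W|^{-1}\sum_wG_\lambda(w\,\cdot)$ is $W$-invariant in $\lambda$. The operator $\mathcal L$, and $p(T)$ for each invariant polynomial $p$, commute with $W$.

**(F2)** For $\lambda,x\in\mathfrak a_+$, as $s\to\infty$,
$$e^{-s\langle\lambda-\rho,x\rangle}F_\lambda(sx)\to\mathbf c(\lambda)=\mathrm{const}\prod_{R^+}\frac{\Gamma(\langle\lambda,\alpha^\vee\rangle+\frac12k_{\alpha/2})}{\Gamma(\langle\lambda,\alpha^\vee\rangle+\frac12k_{\alpha/2}+k_\alpha)}>0.$$

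**(F3)** $\delta^{1/2}(L+|\rho|^2)\delta^{-1/2}=\Delta-V$, where $V=\sum_{R^+}(k_\alpha+2k_{2\alpha}-1)j_\alpha$. Likewise, for $\delta_0=\prod_\Sigma|x_\alpha|^{2\kappa_\alpha}$ and $L_0=\Delta+\nabla\log\delta_0\cdot\nabla$,
$$\delta_0^{1/2}L_0\,\delta_0^{-1/2}=\Delta-\sum_\Sigma\kappa_\alpha(\kappa_\alpha-1)|\alpha|^2x_\alpha^{-2}.$$

**(F4)** $P_t$ is a Markov Feller semigroup commuting with $W$, whose generator extends $\mathcal L|_{C_c^\infty}$. Its kernel is smooth and symmetric, and solves the heat equation.

**(F5)** The Dunkl kernel is entire, and positive for real arguments. It satisfies $E(0,y)=1$, $E(wx,wy)=E(x,y)$, $|E(x,y)|\le E(x,\operatorname{Re}y)$ for real $x$, and
$$x\cdot\nabla_xE(x,y)+\sum_\Sigma\kappa_\alpha\big(E(x,y)-E(x,r_\alpha y)\big)=\langle x,y\rangle E(x,y).$$
The Dunkl Laplacian $\mathcal L_0=L_0-\sum_\Sigma\kappa_\alpha|\alpha|^2x_\alpha^{-2}(1-r_\alpha)$ is essentially self-adjoint on $C_c^\infty\subset L^2(\delta_0)$. Its heat kernel is
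$$p^0_t(x,y)=\mathrm{const}\cdot t^{-n/2-\sum\kappa_\alpha}e^{-(|x|^2+|y|^2)/4t}E(x,y/2t).$$
For $\kappa\equiv1$, Harish-Chandra's formula says that $\sum_wE(x,wy)$ is a positive constant times $\sum_w\det(w)e^{\langle x,wy\rangle}/\prod_\Sigma x_\alpha y_\alpha$.

### Notation and three elementary facts

Let $\alpha_1,\dots,\alpha_n$ be the simple roots and $\omega_1,\dots,\omega_n$ the dual basis. Put $x_i=\langle\alpha_i,x\rangle$ and $m(x)=\min_ix_i$. Let $\sigma=\sum\omega_i=\sum c_i\alpha_i$; then all $c_i>0$. Put
$$\theta(u)=\frac u{1+u},\qquad\gamma_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t},\qquad\langle x\rangle=\sqrt{1+|x|^2}.$$

**(E1)** Let $a,b>0$, $t\ge t_0>0$ and $u=ab/t$. With constants depending on $t_0$,
$$\theta(a+u)\theta(b+u)\asymp\theta(u)+\theta(a)\theta(b)\asymp\theta(u)\Big(1+\frac t{(1+a)(1+b)}\Big).$$
All three expressions are $\asymp1$ if $u\ge1$. If $u\le1$, use $\theta(a+u)\asymp\theta(a)+u$, and note that $u\lesssim\theta(a)\theta(b)$ when $a,b\le1$.

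**(E2)** Let $\Phi(z)$ be a finite product of factors $\theta(uz_\beta)^\nu$, with $u>0$, $\beta\in\Sigma$, $\nu\ge0$. For $z^0\in\overline{\mathfrak a_+}$ and $s>0$, put $z^*=z^0+\sqrt s\,\sigma$ and $\zeta=1+|z-z^0|/\sqrt s$.

Since $z_\beta\lesssim\zeta z^*_\beta$, each factor at $z\in\mathfrak a_+$ is at most $C\zeta^\nu$ times its value at $z^*$. Also $\Phi\asymp\Phi(z^*)$ on a ball of radius $c\sqrt s$ about $z^*$. Hence, uniformly in $s$, $z^0$ and the numbers $u$,
$$\int_{\mathfrak a_+}\gamma_s(z-z^0)\Phi(z)\,dz\asymp\Phi(z^*).$$

**(E3)** Let $\psi\in C^1(\overline{\mathfrak a_+})$ and $x\in\partial\mathfrak a_+$. If $\partial_{\alpha_i}\psi(x)>0$ for all $i$ in $I=\{i:x_i=0\}$, then $x$ is not a maximum point of $\psi$. Indeed, the vector $\xi\in\operatorname{span}\{\alpha_i:i\in I\}$ with $\xi_i=1$ for $i\in I$ points into the chamber, and it is a positive combination of these roots.

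## 3. A Harnack lemma on $W$

For $x,y\in\mathfrak a_+$, put $d_w=\langle x,y-wy\rangle$. Then $d_e=0$ and
$$d_{r_\alpha w}-d_w=\langle\alpha^\vee,wy\rangle x_\alpha,$$
so $d_w$ increases in the Bruhat order.

Call $w'$ a *descent* of $w$ if $w'=ws$ for a simple reflection $s$ and $w'$ is shorter than $w$. Then $d_{w'}\le d_w$. Successive descents lead from any element to $e$.

**Lemma 1.** Let $(h_w)$ be a positive solution on $(0,\infty)$ of
$$th_w'=-td_wh_w+\sum_vB_{wv}(t)h_v,$$
with $h_w/h_e\to1$ as $t\to0$. Suppose that $0\le B_{wv}\le A$, and that $B_{w'w}\ge1/A$ whenever $w'$ is a descent of $w$. Then
$$h_w(t)\le C\,\frac{h_e(t)}{1+td_w},\qquad C=C(A,W).$$

*Proof.* The function $h_e$ is nondecreasing. Fix $T$, and let $\Gamma$ be the finite supremum of $h_w/h_e$ over $w\in W$ and $(0,T]$. We have
$$h_w(t)=e^{-td_w/2}h_w(t/2)+\int_{t/2}^te^{-(t-u)d_w}\sum_vB_{wv}(u)h_v(u)\frac{du}u.\tag{1}$$
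Hence $h_w(t)\le C_1\Gamma h_e(t)/(1+td_w)$ for $t\le T$. It remains to bound $\Gamma$.

If $\Gamma>1$, it is attained at some $(t,w)$. Normalize so that $h_w(t)=\Gamma h_e(t)=1$. Then $td_w\le C_1$, and every $h_v$ is at most $1$ on $(0,t]$. Thus $uh_w'(u)\le A|W|$ there, and $h_w\ge1/2$ on $[(1-\eta)t,t]$ for some $\eta=\eta(A,W)>0$.

For a descent $w'$ of $w$, we have $uh_{w'}'\ge-C_1h_{w'}+h_w/A$ on this interval. So $h_{w'}\ge c$ on $[(1-\eta/2)t,t]$. Repeating this along descents gives $1/\Gamma=h_e(t)\ge c(A,W)$. ∎

## 4. Proof of Theorem 3

In this section $W$ is any finite reflection group. By continuity we may take $x,y\in\mathfrak a_+$. For $A\subset W$, put
$$\deg_A(w)=\sum_{\alpha\in\Sigma:\ r_\alpha w\in A}\kappa_\alpha.$$

**Lemma 2.** There is $C_0=C_0(W)$ with the following property. If $H\ge0$ and no $d_w$ lies in $(H,C_0H]$, then $\deg_A$ is constant on $A=\{w:d_w\le H\}$.

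*Proof.* The set $A$ is closed under descents, so it suffices to compare two elements $w,r_\beta w\in A$. The planes through $\beta$ partition $\Sigma\setminus\{\beta\}$. For such a plane, let $W'$ be the dihedral group generated by the reflections in its roots. It suffices to show that the degree, counted with these roots only, is constant on $A\cap W'w$.

Choose $u\in W'w$ with $uy$ dominant for this subsystem. Let $\beta_1,\beta_2$ be its simple roots, scaled to length $\sqrt2$, with reflections $s_1,s_2$. Put
$$X_i=\langle\beta_i,x\rangle,\quad Y_i=\langle\beta_i,uy\rangle,\quad c=-\langle\beta_1,\beta_2\rangle\ge0,\quad d'_v=d_{vu}-d_u.$$
For $i\ne j$ and any $v\in W'$,
$$d'_{s_i}=X_iY_i,\qquad d'_{s_is_j}=X_1Y_1+X_2Y_2+cX_iY_j,\qquad d'_v\lesssim(X_1+X_2)(Y_1+Y_2).$$
The set $A'=\{v\in W':vu\in A\}$ is a lower set for the Bruhat order of $W'$. Its elements satisfy $d'_v\le H$, and it contains every $v$ with $d'_v\le(C_0-1)H$.

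If $A'$ does not contain both $s_1$ and $s_2$, it is $\{e\}$ or $\{e,s_i\}$, and the degree is constant.

Otherwise $X_1Y_2\cdot X_2Y_1=X_1Y_1\cdot X_2Y_2\le H^2$. So, for large $C_0$, the set $A'$ contains $s_1s_2$ or $s_2s_1$. If it contains both, then either $c=0$ or all $X_iY_j\lesssim H$. In both cases $A'=W'$, and the degree is constant. The remaining case is $A'=\{e,s_1,s_2,s_is_j\}$. There each element has one edge labelled by a conjugate of $s_1$ and one labelled by a conjugate of $s_2$. ∎

Put $h_w(t)=t^{\sum\kappa_\alpha}e^{-t\langle x,y\rangle}E(tx,wy)$. By (F5),
$$th_w'=-td_wh_w+\sum_\Sigma\kappa_\alpha h_{r_\alpha w}.$$
Lemma 1 applies. In particular $0\le th_e'\lesssim h_e$.

**The case $w=e$.** Since $d_{r_\alpha}\asymp x_\alpha y_\alpha$, it suffices to prove
$$h_e(t)\asymp\Omega(t):=\prod_\Sigma\Big(\frac t{1+td_{r_\alpha}}\Big)^{\kappa_\alpha}.$$
The ratio tends to $1$ as $t\to0$. Let $0=H_0<\dots<H_N$ be the values of $d_w$, and let $H_{N+1}=\infty$. We show that $\log(h_e/\Omega)$ has bounded oscillation on each interval $(1/H_{j+1},1/H_j)$.

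If $H_{j+1}\le C_0H_j$, this holds because $th_e'/h_e$ and $t\Omega'/\Omega$ are bounded.

Otherwise put $A=\{w:d_w\le H_j\}$ and $h_A=\sum_Ah_w\asymp h_e$. Lemmas 1 and 2 give
$$th_A'=-\sum_{w\in A}td_wh_w+\sum_{v\in W}\deg_A(v)h_v=\Big(\deg_A(e)+O\big(tH_j+\tfrac1{tH_{j+1}}\big)\Big)h_A.$$
The quantity $t\Omega'/\Omega=\sum\kappa_\alpha/(1+td_{r_\alpha})$ also equals $\deg_A(e)$ up to an error of this size. The errors have bounded integral against $dt/t$ on the interval. This proves the case $w=e$.

**General $w$.** In (1) we have $\int_{t/2}^te^{-(t-u)d}\,du/u\asymp(1+td)^{-1}$. We iterate (1) boundedly many times from $t=1$. All times that occur are then $\asymp1$, and at these times $h_v\lesssim h_e\asymp h_e(1)$.

An optimal chain for $\Lambda_w$ may be taken without repetitions. Iterating along it gives $h_w(1)\gtrsim\Lambda_wh_e(1)$.

Iterating $2|W|$ times gives
$$h_w(1)\lesssim h_e(1)\max\prod_{j=1}^{2|W|}(1+d_{v_j})^{-1}.$$
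Here $v_1=w$, and each step either stays in place or multiplies by a reflection. Given such a walk, let $v$ be a vertex of it with least $d_v$. Erase the loops between $w$ and $v$, and continue from $v$ to $e$ by descents. This discards at least $|W|$ factors, each at most $(1+d_v)^{-1}$. It adds at most $|W|$ factors, each at least $(1+d_v)^{-1}$. So the product is at most $\Lambda_w$. ∎

## 5. Bounded times

We return to the setting of Theorem 1. For $x,y\in\mathfrak a_+$, define
$$K_t(x,y)=\frac{e^{|\rho|^2t}\,\delta(x)^{1/2}\delta(y)^{1/2}\,p^W_t(x,y)}{\gamma_t(x-y)}.$$
Define $K_t^e$ in the same way from $p_t$. Since $\delta(x)^{1/2}\asymp e^{\langle\rho,x\rangle}\prod_\Sigma\theta(x_\alpha)^{\kappa_\alpha}$, Theorem 1 says that
$$K_t^e\asymp K_t\asymp\Theta_t:=\prod_\Sigma\theta\Big(\frac{x_\alpha y_\alpha}t\Big)^{\kappa_\alpha}\Big(1+\frac t{(1+x_\alpha)(1+y_\alpha)}\Big)^{\kappa_\alpha-1}.\tag{2}$$

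**Lemma 3.** For each $T$, we have $K_t\asymp\Theta_t$ for $t\le T$, with constants depending on $T$. There is $t_0>0$ such that $K_t^e\asymp\Theta_t$ for $t\le3t_0$.

*Proof.* The function $J=(\delta/\delta_0)^{1/2}$ is smooth, invariant and bounded below by a positive constant. By (F3), the singular terms cancel in
$$J(\mathcal L+|\rho|^2)J^{-1}-\mathcal L_0=U+\sum_\Sigma U_\alpha(1-r_\alpha),$$
so that $U$ and the $U_\alpha$ are bounded functions. By essential self-adjointness, $\tilde p_t=e^{|\rho|^2t}J(x)J(y)p_t$ is the heat kernel of this bounded perturbation of $\mathcal L_0$.

On invariant functions the perturbation is multiplication by $U$. Trotter's formula gives
$$e^{-Ct}p_t^{0,W}\le\tilde p_t^W\le e^{Ct}p_t^{0,W},$$
where the superscript $W$ again denotes the sum over the orbit of $y$.

The full perturbation sends a function dominated by an invariant function $v$ to one dominated by $Cv$. So the Dyson series gives $|\tilde p_t-p_t^0|\le(e^{Ct}-1)p_t^{0,W}$.

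By Theorem 3, for $x,y\in\mathfrak a_+$,
$$p_t^0\asymp p_t^{0,W}\asymp\gamma_t(x-y)\prod_\Sigma(t+x_\alpha y_\alpha)^{-\kappa_\alpha}.$$
Both assertions follow. ∎

In particular $p_t(x,y)\le C_Tt^{-N}e^{-(|x|-|y|)^2/4t}$ on $\mathfrak a\times\mathfrak a$, for $t\le T$ and some $N$. Apply $P_tf=f+\int_0^tP_s\mathcal Lf\,ds$ to radial cutoffs of $G_\lambda$, and pass to the limit. This gives
$$P_tG_\lambda=e^{(|\lambda|^2-|\rho|^2)t}G_\lambda\qquad(\lambda\in\mathfrak a).\tag{3}$$

## 6. Proof of Theorem 2

In §§6–7 we take $\lambda,x\in\mathfrak a_+$. Put
$$g_w(x)=\frac{\delta(x)^{1/2}e^{-\langle\lambda,x\rangle}G_\lambda(w^{-1}x)}{|W|\,\mathbf c(\lambda)},\qquad M(\lambda,x)=\sum_wg_w=\frac{\delta^{1/2}e^{-\langle\lambda,x\rangle}F_\lambda}{\mathbf c(\lambda)}.$$
The ratios $q_w=g_w/M=G_\lambda(w^{-1}\cdot)/(|W|F_\lambda)$ extend smoothly to $\mathfrak a$.

### 6.1 First-order estimates

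Let $n_\alpha=(e^{x_\alpha}-1)^{-1}$, so that $\nabla\log\delta^{1/2}=\rho+\sum_{R^+} k_\alpha n_\alpha\alpha$. The equations in (F1), evaluated at $w^{-1}x$, become
$$\nabla g_w=-(\lambda-w\lambda)g_w+\sum_{R^+}k_\alpha\big(n_\alpha+\mathbf 1_{w^{-1}\alpha>0}\big)g_{r_\alpha w}\,\alpha.\tag{4}$$

Put $I(w)=\{\beta\in\Sigma:w^{-1}\beta<0\}$ and $\Pi_w(x)=\prod_{\beta\in I(w)}(1+x_\beta)$. For $\alpha\in\Sigma\setminus I(w)$,
$$1+x_\alpha\le\Pi_{r_\alpha w}/\Pi_w\lesssim(1+x_\alpha)^{|\Sigma|}.\tag{5}$$
Equality holds on the left if $w$ is a descent of $r_\alpha w$, since then $I(r_\alpha w)=I(w)\cup\{\alpha\}$.

These inequalities are essentially in [S1, §3]. To check them, note that $\beta\in I(w)$ means $\langle\beta,w\sigma\rangle<0$. Passing from $I(w)$ to $I(r_\alpha w)$ has the following effects.

- The root $\alpha$ is added.
- Another root $\beta$ with $r_\alpha\beta<0$ can be added but not removed. It satisfies $x_\beta\lesssim x_\alpha$.
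- For a pair of positive roots $\beta$ and $r_\alpha\beta=\beta+c\alpha$ with $c>0$, the only possible change is that $\beta$ is replaced by $\beta+c\alpha$.

This proves (5).

Write $D_x=x\cdot\nabla_x$ and $d_w=\langle x,\lambda-w\lambda\rangle$. By (4), the functions $h_w(t)=(\Pi_wg_w)(tx)$ solve a system of the form in Lemma 1. Its diagonal coefficients are $D_x\log\Pi_w$. Each $\alpha\in R^+$ contributes
$$k_\alpha x_\alpha\big(n_\alpha+\mathbf 1_{w^{-1}\alpha>0}\big)\Pi_w/\Pi_{r_\alpha w}$$
to $B_{w,r_\alpha w}$, all evaluated at $tx$. Now $x_\alpha(n_\alpha+1)\asymp1+x_\alpha$, while $x_\alpha n_\alpha$ is bounded and decays exponentially. So (5) gives the hypotheses of Lemma 1. The lemma and the system yield
$$g_w\lesssim\frac{g_e}{\Pi_w(1+d_w)},\qquad|D_x(\Pi_wg_w)|\lesssim g_e.\tag{6}$$

In particular $M\asymp g_e$, that is, $F_\lambda\asymp G_\lambda$ on $\mathfrak a_+$. Since $\Pi_w\ge1+m$ for $w\ne e$,
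$$1-q_e\lesssim\frac1{1+m},\qquad|D_x\log(M/g_e)|\lesssim\frac1{1+m},\qquad|D_x\log g_e|+|D_x^2\log g_e|\lesssim1.\tag{7}$$
For the last bound, differentiate $D_x\log g_e=\sum_vB_{ev}\Pi_vg_v/g_e$, using (6) and $|D_xB_{ev}|\lesssim1$.

Summing (4) over $w$ gives
$$\lambda+\nabla\log M=Y+\sum_ia_i\alpha_i,\qquad Y=\sum_wq_w\,w\lambda,\tag{8}$$
where
$$a_i=\sum_{R^+}k_\alpha\langle\alpha,\omega_i\rangle\Big(n_\alpha+\sum_{w:\,w^{-1}\alpha<0}q_w\Big).$$
The vector $\lambda-Y$ is a nonnegative combination of simple roots, and $\langle\lambda-Y,x\rangle=\sum q_wd_w\lesssim1$. Together with (6), this gives
$$k_{\alpha_i}n_{\alpha_i}\le a_i\lesssim1/x_i,\qquad|\nabla\log M|\lesssim1/m.\tag{9}$$

By (4), $g_e$ is nondecreasing in each coordinate $x_i$. By (F2) and (7), $g_e(s\sigma)\to1$. Hence $g_e\le1$, and $g_e\to1$ as $m(x)\to\infty$ with $\lambda$ fixed.

### 6.2 Away from the walls

Theorem 3 with $\kappa\equiv1$, together with (F5), gives
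$$S(\lambda,x):=\sum_w\det(w)e^{\langle w\lambda-\lambda,x\rangle}\asymp\prod_\Sigma\theta(\lambda_\alpha x_\alpha).\tag{10}$$

**Lemma 4.** There is $m_0$ such that $|\log(M/S)|\lesssim m(x)^{-1/2}$ whenever $m(x)\ge m_0$, uniformly in $\lambda$.

*Proof.* Let $M^-=\sum_w\det(w)g_w$. By (7), it suffices to prove $0\le1-M^-/S\lesssim m^{-1/2}$.

On antisymmetric functions, $\mathcal L=L-2\sum j_\alpha$. So (F3) gives
$$(\Delta+2\lambda\cdot\nabla-V^+)M^-=0,\qquad V^+=V+2\sum_{R^+}j_\alpha.$$
Unlike $V$, this potential is always nonnegative:
$$0\le V^+\lesssim\sum_\Sigma x_\alpha^{-5/2}.$$
The function $S$ solves the same equation without the potential. Both functions are bounded, vanish on the walls, and tend to $1$ as $m\to\infty$.

Let $X$ be the diffusion with generator $\Delta+2\lambda\cdot\nabla$ started at $x$, and let $\tau$ be its exit time from $\mathfrak a_+$. Since $m(X_s)\to\infty$, optional stopping gives
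$$S=\mathbb P(\tau=\infty),\qquad M^-=\mathbb E\big[e^{-\int_0^\infty V^+(X_s)ds};\ \tau=\infty\big].$$
The first formula is known from [BBO]. It follows that
$$0\le S-M^-\lesssim\sum_{\alpha\in\Sigma}\int_0^\infty\mathbb E\big[\langle\alpha,X_s\rangle^{-5/2};\ \tau=\infty\big]\,ds.\tag{11}$$

By the reflection principle and the Markov property, $X_s$ has density $\gamma_s(z-z^0)\Phi(z)$ on the event $\{\tau=\infty\}$, where
$$z^0=x+2s\lambda,\qquad\Phi(z)=S(z/2s,x)\,S(\lambda,z).$$
By (10) and (E2), $\Phi(z^*)\asymp S(\lambda,x)$. We claim that, for some $N$,
$$\Phi(z)\,z_\alpha^{-5/2}\lesssim\zeta^N\,\Phi(z^*)\,(z^*_\alpha)^{-5/2}\big(1+(\sqrt s/z_\alpha)^{1/2}\big).$$
This follows from (E2) if $z_\alpha\ge z^*_\alpha/2$. Otherwise $z_\alpha^*\lesssim\zeta\sqrt s$. The two factors of $\Phi$ belonging to $\alpha$ have the form $\theta(uz_\alpha)$ with $u\le z^*_\alpha/s$, so each satisfies
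$$\theta(uz_\alpha)\le\frac{z_\alpha}{z_\alpha^*}(1+uz_\alpha^*)\,\theta(uz_\alpha^*)\lesssim\zeta^2\frac{z_\alpha}{z_\alpha^*}\,\theta(uz^*_\alpha).$$
This proves the claim.

The singularity $z_\alpha^{-1/2}$ is integrable. Hence the expectation in (11) is at most
$$CS\,(z_\alpha^*)^{-5/2}\le CS\,(m(x)+\sqrt s)^{-5/2}.$$
Integrating in $s$ completes the proof. ∎

### 6.3 Up to the walls

By (3),
$$M(\lambda,x)=\int_{\mathfrak a_+}\gamma_1(z-x-2\lambda)K_1(x,z)M(\lambda,z)\,dz.$$
By Lemma 3, $K_1(x,z)\asymp\prod\theta(x_\alpha z_\alpha)^{\kappa_\alpha}$. By Lemma 4, $M(\lambda,z)\asymp S(\lambda,z)$ when $m(z)\ge m_0$. By monotonicity of $g_e$, we also have $M(\lambda,z)\lesssim S(\lambda,z+m_0\sigma)$ for every $z\in\mathfrak a_+$.

Use the pointwise bound in (E2) for an upper bound. For a lower bound, integrate over a small ball about $x+2\lambda+(m_0+1)\sigma$. With $z^*=x+2\lambda+\sigma$, we obtain
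$$M\asymp\prod_\Sigma\theta(x_\alpha z^*_\alpha)^{\kappa_\alpha}\theta(\lambda_\alpha z^*_\alpha)\asymp\prod_\Sigma\theta(x_\alpha+\lambda_\alpha x_\alpha)^{\kappa_\alpha}\theta(\lambda_\alpha+\lambda_\alpha x_\alpha).$$
By (E1) with $t=1$,
$$M(\lambda,x)\asymp\prod_\Sigma\theta(\lambda_\alpha x_\alpha)\,\theta(x_\alpha+\lambda_\alpha x_\alpha)^{\kappa_\alpha-1}.\tag{12}$$

Substitute this into $F_\lambda=\mathbf c(\lambda)\delta^{-1/2}e^{\langle\lambda,x\rangle}M$. We get the expression in Theorem 2 multiplied by $\mathbf c(\lambda)\prod\lambda_\alpha(1+\lambda_\alpha)^{\kappa_\alpha-1}$. Letting $x\to0$ shows that this factor is $\asymp1$. Continuity extends the estimate to the closed chamber. ∎

## 7. Two further properties of $M$

The first property is approximate invariance under $(\lambda,x)\mapsto(\lambda/s,sx)$. Put $D_\lambda=\lambda\cdot\nabla_\lambda$.

**Lemma 5.** The function $\mathcal E=(D_x-D_\lambda)\log M$ satisfies $|\mathcal E|\lesssim(1+m(x))^{-1/4}$.

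*Proof.* Consider the holomorphic function $z\mapsto e^{-z\langle\lambda,x\rangle}F_{z\lambda}(x)$ on $|z-1|\le1/2$. By (F1) and Theorem 2, its modulus is at most a constant times its value at $1$. Cauchy's estimate bounds its first two logarithmic derivatives at $1$. The product formula and Stirling's formula bound $D_\lambda\log\mathbf c$ and $D^2_\lambda\log\mathbf c$. So $D_\lambda^j\log M$ is bounded for $j=1,2$.

The same argument, with (F5) and (10), bounds $D_\lambda^j\log S=D_x^j\log S$. By (7), $\mathcal E$ is bounded.

Now let $m=m(x)\ge m_0$. For $s\ge0$, the functions
$$s\mapsto\log(M/S)(e^s\lambda,x),\qquad s\mapsto\log(g_e/S)(\lambda,e^sx)$$
are $O(m^{-1/2})$ and have bounded second derivatives. Taylor's formula with step $m^{-1/4}$ shows that their derivatives at $0$ are $O(m^{-1/4})$. We conclude using $(D_x-D_\lambda)\log S=0$ and (7). ∎

We next construct a barrier. Take a smooth $\vartheta$ with $0\le\vartheta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
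$$f(x)=\sum_jc_j\int_0^{x_j}(1+u^{3/4})\,\vartheta(u/\varepsilon)\,du.$$
This function is bounded, nonnegative, $C^1$ on $\overline{\mathfrak a_+}$ and smooth inside. Both $\nabla f$ and $x\cdot\nabla f$ are bounded, and $\nabla f$ is a nonnegative combination of simple roots.

We have $\sum_jc_j\langle\alpha_j,\alpha_i\rangle=1$, and $\langle\alpha_j,\alpha_i\rangle\le0$ for $j\ne i$. Hence $\partial_{\alpha_i}f\ge1-C\varepsilon^{3/4}$ where $x_i\le\varepsilon$. Fix $\varepsilon$ small. Then
$$\partial_{\alpha_i}f\ge\tfrac12\ \text{ where }x_i\le\varepsilon,\qquad\Delta f\ge c\,m^{-1/4}-C.\tag{13}$$

The second property gives a sign to the part of the drift (8) that is large when $\lambda$ is large.

**Lemma 6.** $Y(x)\in\overline{\mathfrak a_+}$ for every $x\in\overline{\mathfrak a_+}$.

*Proof.* Constants in this proof may depend on $\lambda$. The field $Y$ is smooth and bounded on $\mathfrak a$, and $Y(wx)=wY(x)$. The components of $F_\lambda Y$ are eigenfunctions of $\mathcal L$ with the same eigenvalue as $F_\lambda$. Therefore $L^\lambda Y=\mathcal BY$, where
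$$L^\lambda=L+2\nabla\log F_\lambda\cdot\nabla=\Delta+2\Big(Y+\sum a_i\alpha_i\Big)\cdot\nabla,$$
$$\langle\mathcal B\xi,\xi'\rangle=\sum_{R^+}\frac{k_\alpha\,\xi_\alpha\xi'_\alpha}{2\sinh^2(x_\alpha/2)}.$$
The matrix $\mathcal B$ is positive semidefinite, and
$$\langle\mathcal B\omega_j,\alpha_i\rangle\le0\qquad(i\ne j).\tag{14}$$
To see (14), note that multiples of $\alpha_i$ contribute nothing. Pair each remaining $\alpha$ with $r_{\alpha_i}\alpha$. The two roots have the same nonnegative product with $\omega_j$ and opposite products with $\alpha_i$. The one with positive product has the larger $x_\alpha$, hence the smaller weight.

By (7), there is $m_1$ such that $Y(x)\in\mathfrak a_+$ when $m(x)>m_1$. Choose $s>0$ so small that each $\lambda^i=\lambda-s\alpha_i$ lies in $\mathfrak a_+$ and $|\lambda^i|<|\lambda|$. By Theorem 2,
$$L^\lambda(F_{\lambda^i}/F_\lambda)=(|\lambda^i|^2-|\lambda|^2)F_{\lambda^i}/F_\lambda\le-ce^{-sx_i}.$$
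By (9) and (13), $L^\lambda(\langle x\rangle-f)\le C$. So, for small $\eta>0$, the positive function
$$Z=\sum_iF_{\lambda^i}/F_\lambda+\eta\,(\langle x\rangle+\sup f-f)$$
satisfies $L^\lambda Z<0$ on $\{0<m\le m_1\}$. It tends to infinity with $|x|$, and $\partial_{\alpha_i}Z<0$ on the wall $x_i=0$.

Suppose the lemma fails. For small $\eta'>0$, the function $\operatorname{dist}(Y,\overline{\mathfrak a_+})-\eta'Z$ attains a positive maximum at some $x^0\in\overline{\mathfrak a_+}$. Necessarily $m(x^0)\le m_1$.

Write $Y(x^0)=Y^0-d\nu$, where $Y^0$ is the nearest point of $\overline{\mathfrak a_+}$, $d>0$ and $|\nu|=1$. Then $\nu=\sum b_i\alpha_i$, with $b_i\ge0$ and $b_i\langle\alpha_i,Y^0\rangle=0$. We have $-\langle\nu,Y\rangle\le\operatorname{dist}(Y,\overline{\mathfrak a_+})$, with equality at $x^0$. So $\psi=-\langle\nu,Y\rangle-\eta'Z$ is also maximal at $x^0$.

If $x^0$ is interior, then (14) gives, at $x^0$,
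$$L^\lambda\psi=-\langle\nu,\mathcal BY^0\rangle+d\langle\nu,\mathcal B\nu\rangle-\eta'L^\lambda Z>0.$$
This is impossible at a maximum.

If $x^0_i=0$, equivariance gives $\langle\alpha_i,Y(x^0)\rangle=0$. Hence $d\langle\alpha_i,\nu\rangle=\langle\alpha_i,Y^0\rangle\ge0$. If this were positive, then $b_i=0$, which forces $\langle\alpha_i,\nu\rangle\le0$. So $\langle\alpha_i,\nu\rangle=0$, and $\langle\nu,Y\rangle$ is $r_{\alpha_i}$-invariant. Thus $\partial_{\alpha_i}\psi(x^0)>0$ for every such $i$, contradicting (E3). ∎

## 8. Proof of Theorem 1

### 8.1 The radial kernel

Fix $y\in\mathfrak a_+$. For $t\ge2$, evaluate $M$, $Y$, $a_i$ and $\mathcal E$ at $\lambda=y/2t$, and put
$$v(t,x)=\frac{K_t(x,y)}{M(y/2t,x)}=C(t,y)\,\frac{e^{|x|^2/4t}\,p_t^W(x,y)}{F_{y/2t}(x)}.\tag{15}$$
The last expression shows that $v$ is smooth, positive and $W$-invariant in $x\in\mathfrak a$.

By (F3),
$$\partial_tK=\Delta K+\tfrac{y-x}t\cdot\nabla K-VK,\qquad\Delta M+\tfrac yt\cdot\nabla M=VM.$$
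Also $\partial_tM=-D_\lambda M/t$. Hence $\mathcal Av=-\mathcal Ev/t$, where $\mathcal A=\partial_t-\Delta-\mathbf b\cdot\nabla$ and
$$\mathbf b=\frac{y-x}t+2\nabla\log M=-\frac xt+2Y+2\sum_ia_i\alpha_i.$$

Define
$$z=\sigma+y+\frac{x-y}t,\qquad\mu(t,x)=\prod_\Sigma\theta(y_\alpha z_\alpha)^{\kappa_\alpha-1}\asymp\prod_\Sigma\theta\Big(y_\alpha+\frac{x_\alpha y_\alpha}t\Big)^{\kappa_\alpha-1}.$$
By (12) and (E1), $M\mu\asymp\Theta_t$. So we must bound $\psi=\log(v/\mu)$. Lemma 3 bounds it on each $[2,T]\times\overline{\mathfrak a_+}$, uniformly in $y$. It remains to remove the dependence on $T$.

Since $z_\alpha\ge1$, we have $|\nabla\log\mu|\lesssim t^{-1}$ and $|\Delta\log\mu|\lesssim t^{-2}$. Moreover $(\partial_t+\frac{x-y}t\cdot\nabla)\mu=0$. Combine these facts with $\mathcal A\log v=|\nabla\log v|^2-\mathcal E/t$, with (9), and with Lemma 5. We obtain
$$|\mathcal A\psi|\le2|\nabla\psi|^2+Ct^{-2}+Ct^{-1}(m^{-1}+m^{-1/4}),\tag{16}$$
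and $|\partial_{\alpha_i}\psi|\le C/t$ on the wall $x_i=0$.

Put $\xi=x/\sqrt t$. With $f$ and its derivatives evaluated at $\xi$,
$$\mathcal A\big[t^{-1/8}f(x/\sqrt t)\big]=t^{-9/8}\Big[-\tfrac18f+\tfrac12\xi\cdot\nabla f-\Delta f-2\sqrt t\,Y\cdot\nabla f-2\sqrt t\sum_ia_i\partial_{\alpha_i}f\Big].$$
The first two terms in the bracket are bounded. The others are controlled as follows.

- By (13), $\Delta f\ge c\,t^{1/8}m(x)^{-1/4}-C$.
- By Lemma 6, $Y\cdot\nabla f\ge0$.
- By (9) and (13), $2\sqrt t\sum a_i\partial_{\alpha_i}f\ge\sqrt t\sum a_i-C$, because $\sqrt t\,a_i$ is bounded when $\xi_i\ge\varepsilon$.
- By (9), $\sum a_i\gtrsim1/m(x)$ when $m(x)\le1$.

Therefore
$$\mathcal A\big[t^{-1/8}f(x/\sqrt t)\big]\le Ct^{-9/8}-c\,t^{-1}(m^{-1}+m^{-1/4}).\tag{17}$$

Let $\phi=t^{-1/8}\big(Af(x/\sqrt t)+A'\big)$. Choose $A$ so large that $A$ times the negative term in (17) dominates the last term in (16). Require also that $\frac A2t^{-5/8}>C/t$ for $t\ge2$, so that $\partial_{\alpha_i}\phi>|\partial_{\alpha_i}\psi|$ on the wall $x_i=0$.

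For either sign and $\eta>0$, the function
$$\Psi=\pm\psi+\phi-\eta\langle x\rangle$$
attains its maximum on $[2,T]\times\overline{\mathfrak a_+}$. By (E3), the maximum is not on a wall.

Suppose it is attained at a time $t>2$. At that point $\mathcal A\Psi\ge0$, and $\nabla\Psi=0$ gives $|\nabla\psi|\le CAt^{-5/8}+\eta$. By (9) and $|Y|\le|y|$, we have $(\Delta+\mathbf b\cdot\nabla)\langle x\rangle\le C(1+|y|)$. So (16) and (17) give
$$\mathcal A\Psi\le\big(C(1+A^2)-A'/8\big)t^{-9/8}+C\eta(1+|y|)+4\eta^2.$$
Choose $A'$ so that the coefficient of $t^{-9/8}$ is $-1$. The right side is then negative once $\eta$ is small in terms of $T$ and $y$. This is a contradiction.

So the maximum is attained at $t=2$. Letting $\eta\to0$ gives
$$|\psi|\le\sup|\psi(2,\cdot)|+\sup\phi.$$
The constants $A$ and $A'$ do not depend on $T$ or $y$. Hence $K_t\asymp\Theta_t$ for all $t$.

### 8.2 The full kernel

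Since $K_t^e\le K_t$, we need only a lower bound, and only for $t\ge3t_0$.

Let $k^+_\alpha=k_\alpha+1$ if $2\alpha\notin R$, and $k_\alpha^+=k_\alpha$ otherwise. The potential in (F3) for $k^+$ is $V^+$. Let $K^+$ be the normalized radial kernel for $k^+$. We claim that $K^e\ge K^+$.

Take $0\le\varphi\in C_c^\infty(\mathfrak a_+)$. The nonnegative function $u(t,x)=\int\gamma_t(x-y)K^e_t(x,y)\varphi(y)\,dy$ satisfies, in $\mathfrak a_+$,
$$\partial_tu\ge\Big(\Delta-V-\sum j_\alpha\Big)u\ge(\Delta-V^+)u.$$
The analogous function $u^+$ built from $K^+$ solves $\partial_tu^+=(\Delta-V^+)u^+$. It has the same initial value, and it vanishes on the walls and at infinity. Since $V^+\ge0$, the maximum principle gives $u\ge u^+$. This proves the claim.

Applying §8.1 to $k^+$, we get
$$K_s^e(z,z')\gtrsim\prod_\Sigma\theta(z_\alpha z'_\alpha/s)\qquad\text{when }m(z),m(z')\ge\tfrac12.$$

Let $(z,z')$ be the positions at times $t_0$ and $t-t_0$ of the Brownian bridge from $x$ to $y$ of duration $t$, with kernel $\gamma$. The semigroup law gives
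$$K_t^e(x,y)\ge\mathbb E\big[K^e_{t_0}(x,z)\,K^e_{t-2t_0}(z,z')\,K^e_{t_0}(z',y);\ z,z'\in\mathfrak a_+\big].$$
The covariance of $(z,z')$ is bounded above and below, uniformly in $t\ge3t_0$. So, with probability bounded below, both points lie within a small fixed distance of their means shifted by $\sigma$. On that event $m(z),m(z')\ge\frac12$, and
$$z_\alpha\asymp1+x_\alpha+y_\alpha/t,\qquad z'_\alpha\asymp1+y_\alpha+x_\alpha/t.$$
Lemma 3 now gives
$$K_t^e(x,y)\gtrsim\prod_\Sigma\Big[\theta\Big(x_\alpha+\frac{x_\alpha y_\alpha}t\Big)\theta\Big(y_\alpha+\frac{x_\alpha y_\alpha}t\Big)\Big]^{\kappa_\alpha}\theta\Big(\frac{(1+x_\alpha)(1+y_\alpha)}t\Big).$$
By (E1), the right side is $\asymp\Theta_t$. This proves (2), and Theorem 1 follows by continuity. ∎

## 9. Proof of Theorem 4

Put $Q_t=e^{-(r^2-|\rho|^2)t}P_t$. By (3), the functions in Theorem 4 belong to $\mathcal H_r$. By (7) and continuity in $\lambda$,
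$$q_w(vx)=q_{v^{-1}w}(x)\to\mathbf 1_{v=w}\quad\text{as }m(x)\to\infty,\ \text{uniformly in }\lambda\in\overline{\mathfrak a_+}.\tag{18}$$
In particular, for each $\lambda\in\overline{\mathfrak a_+}$, the functions $G_\lambda(w^{-1}\cdot)$ are linearly independent.

**Step 1: uniqueness.** Suppose that signed measures $\nu_w$ represent $0$. Apply $p(T)$ for invariant polynomials $p$. These polynomials are dense in $C(\mathbb S_r)$, so the measure $\sum_wG_\lambda(w^{-1}x)\,\nu_w(d\lambda)$ vanishes for every $x$. Let $x$ run through one orbit far from the walls. By (18), the resulting matrix is invertible for every $\lambda$. So all $\nu_w$ vanish.

**Step 2: invariant functions.** Let $h\in\mathcal H_r$ be $W$-invariant. For $x\in\overline{\mathfrak a_+}$ and $t\ge2+|x|^2$, §8.1 gives $v(t,x)\asymp\mu(t,x)\asymp\mu(t,0)\asymp v(t,0)$. By (15),
$$p_t^W(x,y)\asymp p_t^W(0,y)\,F_{y/2t}(x).$$
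Inserting this in $h=Q_th$ gives $h(x)\asymp\int F_\lambda(x)\,d\nu^t(\lambda)$, where $\nu^t$ is a measure of mass $h(0)$ on $\overline{\mathfrak a_+}$.

By Theorem 2, $F_\lambda(x+\sigma)/F_\lambda(x)\to\infty$ as $|\lambda|\to\infty$. So, as $t\to\infty$, the $\nu^t$ are tight and each function $\lambda\mapsto F_\lambda(x)$ is uniformly integrable. A weak limit $\nu$ therefore satisfies $h\asymp\int F_\lambda\,d\nu$.

Applying $Q_s$ gives $h\asymp\int e^{s(|\lambda|^2-r^2)}F_\lambda\,d\nu$, with the same constants. Letting $s\to\infty$, we obtain
$$cI\le h\le CI,\qquad I=\int_{\mathbb S_r}F_\lambda\,d\nu,$$
with $c$ and $C$ independent of $h$. The remainder $h-cI$ is invariant, lies in $\mathcal H_r$, and is at most $(1-c/C)h$. Iterating and summing the measures represents $h$ exactly as an integral of the $F_\lambda$ over $\mathbb S_r$.

By Step 1, an inequality between invariant elements of $\mathcal H_r$ implies the same inequality between their measures.

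**Step 3: functions dominated by one $F_\lambda$.** Fix $\lambda\in\mathbb S_r$, and consider the Markov semigroup $\tilde Q_tu=F_\lambda^{-1}Q_t(F_\lambda u)$. By Step 2, its bounded $W$-invariant harmonic functions are constant.

Let $u$ be a column of $N$ linearly independent bounded real harmonic functions for $\tilde Q_t$. Put
$$\Gamma(x)=\sum_wu(wx)\,u(wx)^{\mathsf T}.$$
By Jensen's inequality, $\tilde Q_t\Gamma$ increases with $t$ in the order of symmetric matrices. Its limit is bounded, invariant and harmonic. So the limit is a constant matrix $\Gamma_\infty$, and $\Gamma(x)\le\Gamma_\infty$ for all $x$. Linear independence makes $\Gamma_\infty$ positive definite.

The matrix $\Gamma_\infty^{-1/2}\Gamma(x)\Gamma_\infty^{-1/2}$ is at most the identity and has rank at most $|W|$. Its trace is therefore at most $|W|$. Applying $\tilde Q_t$ and letting $t\to\infty$ gives $N\le|W|$.

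Hence every solution of $Q_th=h$ with $|h|\le CF_\lambda$ is a linear combination of the $G_\lambda(w^{-1}\cdot)$. If $h\ge0$, its coefficients are nonnegative by (18).

By (F1), $G_{-\rho}=1$. Since $-\rho\in W\rho$, we get $F_\rho=1$. Taking $\lambda=\rho$ proves the assertion about bounded harmonic functions.

**Step 4: the general case.** Let $\mathcal K=\{h\in\mathcal H_r:h(0)=1\}$. Step 2, applied to $H=\sum_wh(w\,\cdot)\ge h$, gives a uniform exponential bound on $\mathcal K$. The identity $h=Q_1h$ and the Gaussian bound of §5 then show that $\mathcal K$ is equicontinuous and closed. So it is compact for locally uniform convergence.

The elements of $\mathcal K$ that have the required representation form a compact convex subset. By the Krein–Milman theorem, it suffices to show that this subset contains every extreme point $h$.

Write $H=\int_{\mathbb S_r}F_\lambda\,d\nu$. Suppose $\nu=\nu_1+\nu_2$, with nonzero mutually singular parts. Let $H=H_1+H_2$ be the corresponding decomposition. The decreasing limits
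$$h_j=\lim_{t\to\infty}Q_t\min(h,H_j)$$
lie in $\mathcal H_r$, and satisfy $h_j\le\min(h,H_j)$ and $h_1+h_2\ge h$. One of them, say $h_1$, is nonzero. Extremality gives $h_1=ch$ with $c>0$. Summing over $W$ gives $cH\le|W|H_1$. By Step 2, $c\nu\le|W|\nu_1$, which is impossible.

So $\nu$ is a point mass, and Step 3 gives the representation of $h$. ∎

**Remark.** In [S2], the bounded harmonic functions are spanned by the probabilities that the Heckman–Opdam process ends in the chamber $w\mathfrak a_+$. That process eventually stops jumping and moves away from all walls. By (18) and martingale convergence, these probabilities equal $G_\rho(w^{-1}x)/|W|$.

## References

[AJ] J.-Ph. Anker, L. Ji, Heat kernel and Green function estimates on noncompact symmetric spaces, *Geom. Funct. Anal.* 9 (1999).

[AO] J.-Ph. Anker, P. Ostellari, The heat kernel on noncompact symmetric spaces, in *Lie Groups and Symmetric Spaces*, Amer. Math. Soc., 2003.

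[AT] J.-Ph. Anker, B. Trojan, Optimal bounds for the Dunkl kernel in the dihedral case, arXiv:2310.14830.

[BBO] Ph. Biane, Ph. Bougerol, N. O'Connell, Littelmann paths and Brownian paths, *Duke Math. J.* 130 (2005).

[DH] J. Dziubański, A. Hejna, Upper and lower bounds for Dunkl heat kernel, arXiv:2111.03513.

[GJT] Y. Guivarc'h, L. Ji, J. C. Taylor, *Compactifications of Symmetric Spaces*, Birkhäuser, 1998.

[GS1] P. Graczyk, P. Sawyer, Sharp estimates for $W$-invariant Dunkl and heat kernels in the $A_n$ case, arXiv:2111.13529.

[GS2] P. Graczyk, P. Sawyer, Sharp estimates for the hypergeometric functions related to root systems of type $A$ and of rank 1, 2022.

[GS3] P. Graczyk, P. Sawyer, A formula and sharp estimates for the Dunkl kernel for the root system $A_2$, *J. Lie Theory* (2024).

[GS4] P. Graczyk, P. Sawyer, Sharp estimates for the Opdam–Cherednik $W$-invariant heat kernel for the root system $A_1$, arXiv:2304.07009.

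[HS] G. Heckman, H. Schlichtkrull, *Harmonic Analysis and Special Functions on Symmetric Spaces*, Academic Press, 1994.

[La] L. Langen, Uniform bounds on the Dunkl kernel, arXiv:2607.02176.

[MS] C. McSwiggen, S. Sahi, The Opdam–Cherednik kernel is the Laplace transform of a positive measure, arXiv:2606.15185.

[NPP] E. K. Narayanan, A. Pasquale, S. Pusti, Asymptotics of Harish-Chandra expansions, bounded hypergeometric functions associated with root systems, and applications, *Adv. Math.* 252 (2014).

[O] E. Opdam, Harmonic analysis for certain representations of graded Hecke algebras, *Acta Math.* 175 (1995).

[P] P. Plewa, Sharp estimates for the Jacobi and trigonometric Dunkl heat kernels, arXiv:2609.02576.

[R] M. Rösler, Dunkl operators: theory and applications, arXiv:math/0210366.

[RdJ] M. Rösler, M. de Jeu, Asymptotic analysis for the Dunkl kernel, *J. Approx. Theory* 119 (2002).

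[S1] B. Schapira, Contributions to the hypergeometric function theory of Heckman and Opdam: sharp estimates, Schwartz space, heat kernel, *Geom. Funct. Anal.* 18 (2008).

[S2] B. Schapira, Bounded harmonic functions for the Heckman–Opdam Laplacian, arXiv:0809.4232.
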